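\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\QIC}{\mathrm{QIC}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}

\title{The quantum information complexity of Boolean functions\\ is not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm approximates the quantum information complexity of a total Boolean function from its truth table and input distribution, for any fixed rational error probability in $(0,1/2)$. This quantity is the number of qubits per instance that two entangled parties need in order to evaluate many independent instances. The result also holds for every fixed number of messages. The proof encodes quantum colourings of a graph in the equality case of an entropy inequality. The upper bound comes from a one-message protocol. For the lower bound, we split an arbitrary protocol into its two directions of communication and remove the backward one, using a quantitative form of the operator convexity of $K\ln K$.
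\end{abstract}

\section{Introduction}

We consider the quantum information complexity of a function $f:\mathcal X\times\mathcal Y\to\{0,1\}$, namely
\begin{equation}\label{qic}
\QIC(f,\mu,\eps)=\inf\big\{\QIC(\Pi,\mu):\ \Pi\ \text{computes $f$ with error at most $\eps$ under $\mu$}\big\}.
\end{equation}
Here $\mu$ is a probability distribution on the finite set $\mathcal X\times\mathcal Y$, and $\Pi$ ranges over the protocols in which Alice holds $x$, Bob holds $y$, the two share entanglement and exchange qubits, and Bob outputs a bit. The cost $\QIC(\Pi,\mu)$, recalled in section 2, measures the information about the inputs that the messages carry. Touchette \cite{Tou} introduced (\ref{qic}) and showed that it equals the optimal communication per instance when many independent instances are evaluated together. It is therefore the basic rate of interactive quantum source coding, as well as a tool for communication lower bounds \cite{BGKMT}.

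Formula (\ref{qic}) limits neither the number of messages nor the size of the registers, so it does not say how to calculate the value. In the classical theory, Braverman and Schneider \cite{BS} resolved this difficulty: they gave an algorithm that approximates the zero-error information complexity of any function to any precision. To our knowledge, the computability of (\ref{qic}) has remained open, even for protocols with a single message.

We show that it is not computable, for any fixed rational $\eps\in(0,1/2)$ (Theorem \ref{main}). In particular, there is no computable bound on the size of a nearly optimal protocol.

We first explain the idea informally. The source of undecidability is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY} on nonlocal games. A game with a perfect strategy is a task of cost zero, but it asks for correlated outputs from both parties. A single bit, produced by Bob without communication, gains nothing from entanglement. For a Boolean function, the game must thus be hidden in a task of positive cost, and this cost must be known exactly.

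Suppose, then, that Alice receives a label $x$ and sends a state $\sigma_x$. Bob receives three labels $y=(a,b,c)$ and knows that $x$ is one of them, with probabilities
\begin{equation}\label{prior}
\tfrac13(1-2\eps),\qquad \tfrac23(1-2\eps),\qquad 2\eps .
\end{equation}
He must answer $1$ on $a$ and $0$ on $b$, and may answer anything on $c$. This forces $\sigma_a$ and $\sigma_b$ to be orthogonal, so he learns at least $(1-2\eps)h(1/3)$ bits, where $h$ is the binary entropy. Equality holds exactly when he learns nothing about whether $x=c$, that is, when
\begin{equation}\label{rel}
\sigma_a\sigma_b=0\qquad\text{and}\qquad \sigma_c=\tfrac13\sigma_a+\tfrac23\sigma_b .
\end{equation}
Alice does not know the triple, so one family $(\sigma_x)$ has to satisfy (\ref{rel}) for all triples at once. Now (\ref{rel}) says that $\sigma_a$ is cut out of $\sigma_c$ by a projection of weight $1/3$ that commutes with $\sigma_c$. Systems of such relations can express that a graph has a quantum $3$-colouring, and this is undecidable.

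Two points are missing from this sketch. The free answer on $c$ must be replaced by the value of a function; we use a long inner product, which no cheap protocol can predict. More seriously, Bob may reply, and then his state depends on $y$ as well as on $x$. A nearly optimal protocol can spend only a little information on his replies, but it may spread this over very many rounds, and estimates made round by round do not add up. The effect is real: for the AND function, under a distribution that omits $(1,1)$, the cost of correct protocols tends to zero as the number of rounds grows \cite{BGKMT}.

We overcome this by passing to many instances, where small information becomes small communication. We then treat the two directions separately. Alice's messages are controlled by the chain rule for mutual information. Bob's messages are replaced by a postselection, whose dependence on each coordinate of his input is controlled by a telescoping sum of Jensen gaps (Proposition \ref{oneway}). This gives a lower bound (Theorem \ref{lower}) that complements the one-message upper bound (Theorem \ref{upper}).

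The identification of classical information complexity with amortized communication is due to Ma and Ishwar \cite{MI} and to Braverman and Rao \cite{BR}. The question of its computability was raised in \cite{BGPW}. On the quantum side we rely on the compression theorem of \cite{Tou}, and our use of the chain rule follows the direct sum argument there and its reformulation in \cite{LT}. Nonlocal games were embedded in another rate problem, that of multiple access channels, in \cite{LALS}. Their reduction to the colouring game of \cite{CMNSW} is due to Ji \cite{Ji} and Harris \cite{Har}; see also \cite{CM}.

Replacing messages by guessed teleportation outcomes is a standard device, used with the discrepancy method in \cite{LS}; for the inner product see also \cite{CDNT}. Extracting one coordinate from a postselected protocol is the usual scheme of quantum parallel repetition and direct product theorems \cite{BVY,JK}. Those proofs need an anchoring symbol, which would destroy the equality case (\ref{rel}). We avoid it by using the resolvent map of Lemma \ref{resolvent}, which we take from the recent proof of parallel repetition for general entangled games \cite{OAI}. A related inequality appears in \cite{Kim}.

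Section 2 constructs the functions. Section 3 bounds their information complexity from both sides and proves the main theorem. Section 4 works through an example, and section 5 lists what remains open. Two auxiliary proofs are deferred to the appendix.

\section{Encoding graph colourings in a Boolean function}

All registers are finite dimensional. Entropies are in bits, and $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms. We use freely the chain rule, data processing, and the inequalities of Holevo, Fano and Pinsker; see \cite{Wil}.

In a \emph{protocol}, the parties keep their inputs in registers $X$ and $Y$, which serve only as controls. They start from a pure state that does not depend on the inputs, and they alternately apply local isometries and send registers $C_1,\dots,C_T$ of prescribed dimensions. Bob obtains his output from a final measurement. The \emph{length} of $C_t$ is $\log_2\dim C_t$. The inputs are purified as
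\begin{equation}\label{pur}
\sum_{x,y}\sqrt{\mu(x,y)}\,|x\rangle_X|y\rangle_Y|x\rangle_{X'}|y\rangle_{Y'},
\end{equation}
where neither party holds $R=X'Y'$. If $M_t$ denotes everything held by the receiver of $C_t$ just before it arrives, then
\[
\QIC(\Pi,\mu)=\frac12\sum_{t=1}^T I(R;C_t\,|\,M_t).
\]
Using the inputs only as controls does not change the infimum (\ref{qic}); see \cite{LT}. We write $\QIC^T$ for the infimum over protocols with at most $T$ messages, the first sent by Alice.

We need two known results. The first is the compression theorem.

\begin{proposition}[\cite{Tou}]\label{compress}
Let $\Pi$ compute $f$ with error at most $\eps$ under $\mu$, and let $\delta>0$. For all large $n$, there is a protocol for $n$ independent instances that has total length at most $n(\QIC(\Pi,\mu)+\delta)$ and errs on each instance with probability at most $\eps+\delta$.
\end{proposition}

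For the second, let $G$ be a finite simple graph. Two coloured vertices $(v,j)$ and $(w,k)$, with $j,k\in\{1,2,3\}$, are \emph{in conflict} if $v=w$ and $j\ne k$, or if $vw$ is an edge and $j=k$. A \emph{quantum $3$-colouring} is a family of projections $P_{v,j}$ on some $\mathbb C^d$, with $\sum_jP_{v,j}=I$, in which conflicting projections are orthogonal. We call $G$ \emph{approximately $3$-colourable} if, for every $\eta>0$, there are a bipartite unit vector $\psi$ and POVMs $(A_{v,j})_j$ and $(B_{v,j})_j$ with
\[
\langle\psi,(A_{v,j}\otimes B_{w,k})\psi\rangle\le\eta\qquad\text{for all conflicting pairs.}
\]

\begin{proposition}[\cite{JNVWY,Har}]\label{mip}
There is an algorithm that maps each Turing machine $M$ to a graph $G_M$ with the following properties. If $M$ halts on the empty input, then $G_M$ has a quantum $3$-colouring. If it does not halt, then $G_M$ is not approximately $3$-colourable.
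\end{proposition}

Indeed, \cite{JNVWY} produces a synchronous game that has a perfect finite-dimensional strategy in the first case and entangled value at most $1/2$ in the second. The explicit construction of \cite{Har} turns a synchronous game into a $3$-colouring game. It preserves, in both directions, the existence of a perfect strategy among finite-dimensional correlations and among their limits.

The following data are fixed for the rest of the paper.

\begin{assumption}\label{ass}
(i) The error $\eps$ is a rational number in $(0,1/2)$.

(ii) $\Lambda$ is a finite set of labels, and $\T$ is a nonempty set of ordered triples $y=(a_y,b_y,c_y)$ of distinct labels. Every label occurs in some triple.
\end{assumption}

\subsection{Triple systems}

A family $(\sigma_x)_{x\in\Lambda}$ of density operators on a common space \emph{realizes} $\T$ if (\ref{rel}) holds for every triple. The \emph{defect} of an arbitrary family is
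\[
\max_{y\in\T}\ \max\Big\{2-\|\sigma_{a_y}-\sigma_{b_y}\|_1,\ \big\|\sigma_{c_y}-\tfrac13\sigma_{a_y}-\tfrac23\sigma_{b_y}\big\|_1\Big\}.
\]
We denote by $d(\T)$ the infimum of the defect over all families, in all dimensions.

To a graph $G$ we attach a system $\T_G$. Its labels are a root $o$, two labels $\alpha$ and $\bar\alpha$ for each coloured vertex $\alpha=(v,j)$, and one label $[\alpha\alpha']$ for each conflicting pair, taken in a fixed order. Its triples are
\begin{equation}\label{triples}
(\alpha,\bar\alpha,o)\qquad\text{and}\qquad(\alpha,\alpha',[\alpha\alpha']).
\end{equation}

\begin{proposition}\label{graph}
(i) If $G$ has a quantum $3$-colouring, then $\T_G$ has a realization.

(ii) If $d(\T_G)=0$, then $G$ is approximately $3$-colourable.
\end{proposition}

\begin{proof}
(i) Replace $P_{v,j}$ by $P_{v,j}\oplus P_{v,j+1}\oplus P_{v,j+2}$, with colours read modulo $3$. This is a quantum $3$-colouring on $\mathbb C^{3d}$ in which every projection has rank $d$. The states
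\[
\sigma_o=\frac{I}{3d},\qquad \sigma_\alpha=\frac{P_\alpha}{d},\qquad \sigma_{\bar\alpha}=\frac{I-P_\alpha}{2d},\qquad \sigma_{[\alpha\alpha']}=\tfrac13\sigma_\alpha+\tfrac23\sigma_{\alpha'}
\]
satisfy (\ref{rel}). Part (ii) is proved in Appendix A.
\end{proof}

\subsection{The functions $f_m$}

Let $\nu$ be the law of the following pair $(X,Y)$. The triple $Y$ is uniform in $\T$, and $X$ equals $a_Y$, $b_Y$ or $c_Y$ with the probabilities (\ref{prior}). For $m\ge1$, Alice's input is $(x,r)\in\Lambda\times\mathbb F_2^m$ and Bob's input is $(y,s)\in\T\times\mathbb F_2^m$. Under $\mu_m$, the pair $(x,y)$ has law $\nu$, and $r$ and $s$ are uniform and independent of each other and of $(x,y)$. We define the total function
\begin{equation}\label{fm}
f_m\big((x,r),(y,s)\big)=
\begin{cases}
1&\text{if }x=a_y,\\
r\cdot s \pmod 2&\text{if }x=c_y,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
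We also set
\[
\kappa=\tfrac12(1-2\eps)\,h(1/3),\qquad
\gamma(e)=(1-2\eps)\,h\Big(\min\Big\{\frac{e}{1-2\eps},\frac12\Big\}\Big).
\]
Note that $\kappa<1/2$, and that $\gamma$ is continuous, concave and nondecreasing, with $\gamma(0)=0$.

The next lemma is a stable form of the entropy inequality from the introduction. The states in it may depend on both inputs.

\begin{lemma}\label{fano}
Under Assumption \ref{ass}, let $(X,Y)$ have law $\nu$, and let a register $B$ be in the state $\beta_{x,y}$ when $(X,Y)=(x,y)$. Let the bit $Z$ be the outcome of a measurement of $B$ that depends on $Y$, and put
\[
e=\Prob(X=a_Y,\,Z=0)+\Prob(X=b_Y,\,Z=1),\qquad
N=\E\big\|\beta_{c_Y,Y}-\tfrac13\beta_{a_Y,Y}-\tfrac23\beta_{b_Y,Y}\big\|_1^2 .
\]
Then
\begin{align}
I(X;B\,|\,Y)&\ge 2\kappa-\gamma(e)+\eps(1-2\eps)N,\label{fano1}\\
\E\big[2-\|\beta_{a_Y,Y}-\beta_{b_Y,Y}\|_1\big]&\le \frac{6e}{1-2\eps}.\label{fano2}
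\end{align}
\end{lemma}

\begin{proof}
Let $W$ be the indicator of $\{X=c_Y\}$. It is a function of $(X,Y)$ and is independent of $Y$. By the chain rule,
\[
I(X;B\,|\,Y)=I(W;B\,|\,Y)+(1-2\eps)\,I(X;B\,|\,Y,W=0).
\]
The inequalities of Holevo and Fano show that the last term is at least $2\kappa-\gamma(e)$. For two states $\beta,\beta'$ with weights $q$ and $1-q$, Pinsker's inequality bounds the Holevo information from below by $q(1-q)\|\beta-\beta'\|_1^2/(2\ln2)$. With $q=2\eps$, this gives $I(W;B\,|\,Y)\ge\eps(1-2\eps)N$, and (\ref{fano1}) follows.

Next, for each $y$,
\[
2-\|\beta_{a_y,y}-\beta_{b_y,y}\|_1\le 2\,\Prob(Z=0\,|\,a_y,y)+2\,\Prob(Z=1\,|\,b_y,y).
\]
Both labels have conditional probability at least $(1-2\eps)/3$, so averaging over $y$ gives (\ref{fano2}).
\end{proof}

\section{The information complexity of the functions $f_m$}

We show that $\kappa$ separates the realizable systems from those with $d(\T)>0$.

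\subsection{Upper bound for the information complexity}

\begin{theorem}\label{upper}
Under Assumption \ref{ass}, if $\T$ has a realization, then $\QIC^1(f_m,\mu_m,\eps)\le\kappa$ for every $m\ge1$.
\end{theorem}

\begin{proof}
Alice prepares a purification of $\sigma_x$ and sends the register $C$ that carries $\sigma_x$. Bob measures the support projection of $\sigma_{a_y}$ and outputs the result. He is always right if $x\in\{a_y,b_y\}$. If $x=c_y$, he outputs $1$ with probability $1/3$, independently of $r$ and $s$. Since $\Prob(r\cdot s=1)=(1-2^{-m})/2$, he is then wrong with probability $1/2-2^{-m}/6$. The total error is therefore less than $\eps$.

Write $\tilde X$ and $\tilde Y$ for the full inputs, including $r$ and $s$. Once Alice's registers are traced out, the copy of $\tilde X$ in $R$ is classical, and given its value $C$ is in a product state with the rest. Hence $I(R\tilde Y;C)=I(\tilde X;C)$. The state of $C$ depends only on the label, so
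\[
I(R;C\,|\,\tilde Y)=I(\tilde X;C)-I(\tilde Y;C)=I(X;C\,|\,Y).
\]
Given $Y=(a,b,c)$, the average state of $C$ is $\sigma_c$, by (\ref{rel}). With $S$ the von Neumann entropy, the orthogonality of $\sigma_a$ and $\sigma_b$ gives
\[
I(X;C\,|\,Y=y)=(1-2\eps)\big(S(\sigma_c)-\tfrac13S(\sigma_a)-\tfrac23S(\sigma_b)\big)=2\kappa .\qedhere
\]
\end{proof}

\subsection{Lower bound for the information complexity}

For a given protocol, let $Q_A$ and $Q_B$ be the total lengths of the messages sent by Alice and by Bob. We begin by writing the protocol as one message followed by a postselection.

\begin{lemma}\label{factor}
Let $\psi_{x,y}$ be the final joint state of the work registers on inputs $(x,y)$, and put $p=4^{-Q_B}$. There are a space $\HH$, unit vectors $\varphi_x$ in the tensor product of Alice's final work space with $\HH$, and contractions $L_y$ from $\HH$ to Bob's final work space, such that
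\begin{equation}\label{fact}
\psi_{x,y}=p^{-1/2}(I\otimes L_y)\varphi_x .
\end{equation}
The marginals $\rho_x$ of $\varphi_x$ on $\HH$ satisfy $\rho_x\le4^{Q_A}\tau$, for one density operator $\tau$.
\end{lemma}

\begin{proof}
For each message $C$ of Bob, add a maximally entangled state $\Phi$ on two copies $C'C''$ of $C$, and give $C'$ to Bob and $C''$ to Alice. Alice runs her whole part of the protocol with $C''$ in place of $C$, and sends all her messages. Let $\varphi_x$ be the resulting state. The space $\HH$ consists of her messages and of Bob's initial registers, including the $C'$.

Bob now runs his part. Instead of sending $C$, he applies the functional $\langle\Phi|_{CC'}$. The composition of his operations is a contraction $L_y$. Operations on different registers commute, and $\langle\Phi|_{CC'}|\Phi\rangle_{C'C''}$ is $1/\dim C$ times the identity map from $C$ to $C''$. This proves (\ref{fact}).

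The marginal $\tau_0$ on Bob's initial registers does not depend on $x$. Alice's messages form a register $D$ of dimension $2^{Q_A}$. The general inequality $\rho_{DE}\le(\dim D)\,I_D\otimes\rho_E$ gives the last claim, with $\tau=2^{-Q_A}I_D\otimes\tau_0$.
\end{proof}

A first consequence is that a short protocol spends almost the whole error allowance on the labels $c_y$.

\begin{lemma}\label{ip}
Under Assumption \ref{ass}, let $m\ge16$. Consider a protocol with $Q_A+Q_B\le n$ that receives $n$ independent inputs of law $\mu_m$ and outputs bits $Z_1,\dots,Z_n$. Then
\[
\frac1n\sum_{i=1}^n\Prob\big(X_i=c_{Y_i},\ Z_i\ne r_i\cdot s_i\big)\ge\eps-2m^{-1/4}.
\]
\end{lemma}

\begin{proof}
Fix all labels and triples, and let $D=\{i:x_i=c_{y_i}\}$. For $i\in D$, put $\xi_i=(-1)^{Z_i+r_i\cdot s_i}$. Take $J\subset D$, fix $r_i$ and $s_i$ for $i\notin J$, and collect the other strings into $r,s\in\mathbb F_2^{m|J|}$. By Lemma \ref{factor},
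\[
\E\Big[\prod_{i\in J}(-1)^{Z_i}\,\Big|\,r,s\Big]=4^{Q_B}\tr(\rho_rO_s),
\]
with Hermitian contractions $O_s$. We can write $\rho_r=\tau^{1/2}F_r\tau^{1/2}$ with $0\le F_r\le4^{Q_A}$. Then $\tr(\rho_rO_s)$ is the Hilbert--Schmidt product of $F_r\tau^{1/2}$ and $\tau^{1/2}O_s$, whose norms are at most $4^{Q_A}$ and $1$. The matrix $((-1)^{r\cdot s})$ has operator norm $2^{m|J|/2}$. Averaging over $r,s$, and then over the fixed strings, we get
\[
\Big|\E\prod_{i\in J}\xi_i\Big|\le\min\big\{1,\,4^n2^{-m|J|/2}\big\}\le\big(4^n2^{-m|J|/2}\big)^{1/\sqrt m}.
\]
With $\theta=m^{-1/4}\le1/2$, expanding the product yields
\[
\E\prod_{i\in D}(1+\theta\xi_i)\le4^{n/\sqrt m}\big(1+\theta\,2^{-\sqrt m/2}\big)^n .
\]
Take logarithms, and use Jensen's inequality and $\ln(1+z)\ge z-z^2$ for $|z|\le1/2$. This gives
\[
\frac1n\sum_{i\in D}\E\xi_i\le\theta+\frac{\ln4}{\theta\sqrt m}+2^{-\sqrt m/2}\le4m^{-1/4}.
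\]
An index $i\in D$ is answered wrongly with probability $(1-\E\xi_i)/2$, and $|D|$ has mean $2\eps n$. Averaging over the labels and triples completes the proof.
\end{proof}

To remove the postselection, we need a square root of $L_y^*L_y$ that varies little with $y$. For a positive semidefinite operator $K$ on $\HH$, define $\Gamma(K):\HH\to L^2((0,\infty);\HH)$ by
\[
(\Gamma(K)v)(u)=K(K+u)^{-1}v .
\]
Let $\phi(k)=k\ln k$, with $\phi(0)=0$. The following lemma is proved in Appendix A.

\begin{lemma}\label{resolvent}
We have $\Gamma(K)^*\Gamma(K)=K$. If $K$ is random, takes finitely many values and has mean $\bar K$, then
\[
\E\big[(\Gamma(K)-\Gamma(\bar K))^*(\Gamma(K)-\Gamma(\bar K))\big]\le\E\,\phi(K)-\phi(\bar K).
\]
\end{lemma}

We come to the main step. It holds for every input law, and its bounds do not involve the number of messages.

\begin{proposition}\label{oneway}
Consider a protocol that receives $n$ independent pairs $(X_i,Y_i)$, each distributed as $(X,Y)$, and outputs bits $Z_1,\dots,Z_n$. For each $i$ there are a register $B_i$, states $\beta^i_{x,y}$ of $B_i$ for $(x,y)$ in the support, and states $\sigma^i_x$ of $B_i$, with the following properties.

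(i) For each $y$ there is a measurement of $B_i$ whose outcome on $\beta^i_{x,y}$ has the law of $Z_i$ given $(X_i,Y_i)=(x,y)$.

(ii) If $B_i$ is in the state $\beta^i_{X,Y}$, then $\sum_iI(X;B_i\,|\,Y)\le2Q_A$.

(iii) $\sum_i\E\|\beta^i_{X,Y}-\sigma^i_X\|_1^2\le6Q_B$.
\end{proposition}

\begin{proof}
\emph{Step 1: Alice's messages.} Purify each pair as in (\ref{pur}), with reference $R_i=X_i'Y_i'$. At any time, let $B$ denote all of Bob's registers, including his inputs, and set
\[
J_i=I(X_i';BR_{<i})-I(X_i;Y_i).
\]
Initially $J_i=0$. Local isometries do not change $J_i$, and it does not increase when Bob sends a register. When he receives a register $C$, it increases by
\[
I(X_i';C\,|\,BR_{<i})\le I(R_i;C\,|\,BR_{<i}).
\]
By the chain rule, the right sides add up to $I(R_1\cdots R_n;C\,|\,B)\le2\log_2\dim C$. At the end of the protocol, therefore, $\sum_iJ_i\le2Q_A$.

In the marginal on $X_i'BR_{<i}$, the registers $X_i'$ and $Y_i$ are classical, because $X_i$ and $Y_i'$ have been traced out. Let $\tilde\beta^i_{x,y}$ be the final state of the remaining registers when these two have the values $x$ and $y$. Then $J_i$ is the conditional Holevo information of this family. Since $Z_i$ is obtained by measuring $B$, the states $\tilde\beta^i_{x,y}$ satisfy (i) and (ii).

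\emph{Step 2: a change of basis.} Apply Lemma \ref{factor}, writing $\bx$ and $\by$ for the input vectors, and let $K_\by=L_\by^*L_\by$. Since $\psi_{\bx,\by}$ is a unit vector,
\begin{equation}\label{const}
0\le K_\by\le I,\qquad \tr(\rho_\bx K_\by)=p\quad\text{for all }\bx,\by .
\end{equation}
Fix $i$, and let $\Omega=(X_{<i},Y_{>i})$, which is independent of $(X_i,Y_i)$. For a value $\omega=(x_{<i},y_{>i})$, define
\begin{align*}
\rho_{\omega,x}&=\E[\rho_\bX\,|\,\Omega=\omega,\,X_i=x],&
K_{\omega,y}&=\E[K_\bY\,|\,\Omega=\omega,\,Y_i=y],\\
\bar K_{\omega,x}&=\E[K_{\omega,Y_i}\,|\,X_i=x],&
L_{\omega,y}&=\sum_{y_{<i}}\sqrt{\Prob(y_{<i}\,|\,x_{<i})}\;|y_{<i},y_{<i}\rangle\otimes L_{(y_{<i},y,y_{>i})}.
\end{align*}
In $\tilde\beta^i_{x,y}$, the registers $X'_{<i}$ and $Y_{>i}$ are classical, while $Y_{<i}Y'_{<i}$ remains in superposition. Thus (\ref{fact}) gives
\[
\tilde\beta^i_{x,y}=\bigoplus_\omega\frac{\Prob(\omega)}p\,L_{\omega,y}\,\rho_{\omega,x}\,L_{\omega,y}^*,
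\qquad L_{\omega,y}^*L_{\omega,y}=K_{\omega,y}.
\]
By Lemma \ref{resolvent}, $\Gamma(K_{\omega,y})=V_{\omega,y}L_{\omega,y}$ for an isometry $V_{\omega,y}$ defined on the range of $L_{\omega,y}$. Put
\[
A_{x,y}=\bigoplus_\omega\sqrt{\Prob(\omega)/p}\;\Gamma(K_{\omega,y})\rho_{\omega,x}^{1/2},\qquad
\bar A_x=\bigoplus_\omega\sqrt{\Prob(\omega)/p}\;\Gamma(\bar K_{\omega,x})\rho_{\omega,x}^{1/2}.
\]
By (\ref{const}), these operators have unit Hilbert--Schmidt norm. Their ranges span a finite-dimensional space, which we take as $B_i$. We define
\[
\beta^i_{x,y}=A_{x,y}A_{x,y}^*,\qquad \sigma^i_x=\bar A_x\bar A_x^* .
\]
Then $\beta^i_{x,y}$ is the image of $\tilde\beta^i_{x,y}$ under an isometry that depends on $y$ but not on $x$. Hence (i) and (ii) continue to hold.

\emph{Step 3: Bob's messages.} For $0\le i\le n$, let
\[
K^{(i)}=\E[K_\bY\,|\,X_{\le i},Y_{>i}],\qquad \Phi_i=\E\,\tr\big(\rho_\bX\,\phi(K^{(i)})\big).
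\]
In the notation of Step 2, $K^{(i-1)}=K_{\Omega,Y_i}$ and $K^{(i)}=\bar K_{\Omega,X_i}$. Moreover, $\E[\rho_\bX\,|\,\Omega,X_i,Y_i]=\rho_{\Omega,X_i}$. We apply Lemma \ref{resolvent} conditionally on $(\Omega,X_i)$, take the trace against $\rho_{\Omega,X_i}$, and average. The result is
\begin{equation}\label{gap}
\E\|\beta^i_{X,Y}-\sigma^i_X\|_1^2\le4\,\E\|A_{X,Y}-\bar A_X\|_2^2\le\frac4p\,(\Phi_{i-1}-\Phi_i).
\end{equation}
Since $0\le K^{(0)}\le I$, we have $\Phi_0\le0$. By (\ref{const}), $\tr(\rho_\bX K^{(n)})=p$, so Jensen's inequality for the spectral measure of $K^{(n)}$ in the state $\rho_\bX$ gives $\Phi_n\ge p\ln p$. Summing (\ref{gap}) over $i$, we obtain the bound $4\ln(1/p)=4Q_B\ln4\le6Q_B$, which is (iii).
\end{proof}

These estimates combine to give the lower bound.

\begin{theorem}\label{lower}
Under Assumption \ref{ass}, if $d(\T)>0$, then there is $\delta>0$ such that
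\[
\QIC(f_m,\mu_m,\eps)\ge\kappa+\delta\qquad\text{for all }m\ge\delta^{-4}.
\]
\end{theorem}

\begin{proof}
Let $0<\delta\le1/2$ and $m\ge\delta^{-4}$, and suppose that $\QIC(f_m,\mu_m,\eps)<\kappa+\delta$. Proposition \ref{compress} provides a protocol for $n$ instances with
\begin{equation}\label{budget}
Q_A+Q_B\le n(\kappa+\delta)\le n
\end{equation}
and error at most $\eps+\delta$ on each instance. Let $e_i$ be the probability that $X_i\in\{a_{Y_i},b_{Y_i}\}$ and $Z_i$ is wrong. By Lemma \ref{ip},
\begin{equation}\label{care}
\frac1n\sum_ie_i\le\delta+2m^{-1/4}\le3\delta .
\end{equation}

From now on, let Alice and Bob generate the strings $r_i$ and $s_i$ themselves, in purified form. This is a protocol with inputs of law $\nu$, and with the same $Q_A$, $Q_B$ and $e_i$. Apply Proposition \ref{oneway} to it. Let $N_i$ be the quantity $N$ of Lemma \ref{fano} for the states $\beta^i_{x,y}$, and let $D_i=\E\|\beta^i_{X,Y}-\sigma^i_X\|_1^2$. From (\ref{fano1}), (\ref{care}) and the concavity of $\gamma$, we find
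\[
2Q_A\ge n\big(2\kappa-\gamma(3\delta)\big)+\eps(1-2\eps)\sum_iN_i,
\qquad\text{while}\qquad 2Q_B\ge\frac13\sum_iD_i .
\]
We add these inequalities and use (\ref{budget}) and (\ref{care}). It follows that some index $i$ satisfies
\[
e_i+\eps(1-2\eps)N_i+\tfrac13D_i\le5\delta+\gamma(3\delta).
\]

Every pair in the support of $\nu$ has probability at least a positive constant that depends only on $\eps$ and $|\T|$. Hence the averages $N_i$ and $D_i$, and the one in (\ref{fano2}), control each of their terms. Replacing $\beta^i_{x,y}$ by $\sigma^i_x$ with the triangle inequality, we see that the family $(\sigma^i_x)$ has defect at most
\[
C\sqrt{5\delta+\gamma(3\delta)},
\]
where $C$ depends only on $\eps$ and $|\T|$. For small $\delta$, this is less than $d(\T)$, which is impossible. Any such $\delta$ has the required property.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
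Fix a rational $\eps\in(0,1/2)$. There is no algorithm that, given a total Boolean function $f$ on a finite set $\mathcal X\times\mathcal Y$ and a rational distribution $\mu$, lists the rational numbers smaller than $\QIC(f,\mu,\eps)$. In particular, no algorithm approximates $\QIC(f,\mu,\eps)$ to a prescribed additive precision. The same statements hold for $\QIC^T$, for each fixed $T\ge1$.
\end{theorem}

\begin{proof}
Given a Turing machine $M$, form the graph $G_M$, the system $\T_{G_M}$ and the pairs $(f_m,\mu_m)$. Recall that $\QIC\le\QIC^T\le\QIC^1$.

If $M$ halts, then Propositions \ref{mip} and \ref{graph}(i) and Theorem \ref{upper} show that all three quantities are at most $\kappa$, for every $m$. If $M$ does not halt, then $d(\T_{G_M})>0$ by Propositions \ref{mip} and \ref{graph}(ii). In this case, Theorem \ref{lower} shows that all three exceed $\kappa$ for large $m$.

Suppose that a listing algorithm exists. Run it on all the pairs $(f_m,\mu_m)$ in parallel, and stop as soon as a listed number is found to exceed the computable real $\kappa$. This procedure stops exactly when $M$ does not halt. The set of non-halting machines would then be recursively enumerable, which is false. Finally, an approximation algorithm would yield a listing algorithm.
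\end{proof}

\begin{corollary}
Fix a rational $\eps\in(0,1/2)$.

(i) The amortized entanglement-assisted quantum communication complexity of total Boolean functions, with error $\eps$ per instance, is not computable.

(ii) There is no computable function $D(|\mathcal X|,|\mathcal Y|,k)$ such that every pair $(f,\mu)$ has a protocol with error at most $\eps$, cost at most $\QIC(f,\mu,\eps)+1/k$, at most $D$ messages, and registers of dimension at most $D$.
\end{corollary}

\begin{proof}
The quantity in (i) equals $\QIC(f,\mu,\eps)$, by \cite{Tou}. For (ii), the protocols of a given size with error at most $\eps$ form an explicit compact semialgebraic set, on which the cost is a computable continuous function. Its minimum can therefore be approximated from below. If $D$ existed, subtracting $1/k$ and letting $k$ vary would list the rationals below $\QIC(f,\mu,\eps)$.
\end{proof}

\section{An example}

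Take $\eps=1/4$, so that $\kappa=h(1/3)/4=0.22957\ldots$. A graph with $N$ vertices and $E$ edges has $3N+3E$ conflicting pairs. Its system therefore has $1+9N+3E$ labels and $6N+3E$ triples.

The triangle gives $37$ labels and $27$ triples. It has an ordinary $3$-colouring, and the realization in Proposition \ref{graph}(i) consists of diagonal states on $\mathbb C^3$. For example, on the label $(v,j)$, Alice sends the cyclic shift of the colouring that gives $v$ the colour $j$. Thus $\QIC(f_m,\mu_m,1/4)\le\kappa$ for all $m$.

The complete graph on four vertices gives $55$ labels and $42$ triples. Here $d(\T_G)>0$. Otherwise, take the projections $P_\alpha$ and the unit vector $\xi$ constructed in Appendix A, for the four vertices with a common colour. The four vectors $P_\alpha\xi$ would be asymptotically orthogonal, with $\langle\xi,P_\alpha\xi\rangle=\|P_\alpha\xi\|_2^2\to1/3$. Bessel's inequality would then give $4/3\le1$. Hence $\QIC(f_m,\mu_m,1/4)>\kappa$ for large $m$, whatever the number of messages and the amount of entanglement.

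For the graphs $G_M$, telling these two behaviours apart is the halting problem.

\section{Conclusions}

We have shown that the quantum information complexity of total Boolean functions, with a fixed positive distributional error, is not computable. The reduction rests on two facts. The equality case of a simple entropy bound imposes operator relations on Alice's states. A protocol that nearly attains the bound yields states that nearly satisfy these relations, however interactive it is.

If any output is accepted on the labels $c_y$, the same proof, without the strings $r,s$ and Lemma \ref{ip}, shows that the zero-error quantum information complexity of tasks with a one-bit output is not computable. Our argument does not cover zero error for total functions, nor error bounded on every input, since in both cases the inner product would have to be computed. It also uses correlated inputs in an essential way, and the gap $\delta$ in Theorem \ref{lower} depends on the instance. Product distributions, and approximation within a fixed constant, are left open.

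\appendix
\section{Proofs of Proposition \ref{graph}(ii) and Lemma \ref{resolvent}}

\begin{proof}[Proof of Proposition \ref{graph}(ii)]
Take a sequence of families whose defects tend to zero. We suppress the index, and $o(1)$ denotes a number, or an operator in trace norm, that tends to zero. Let $\rho=\sigma_o$ and $\xi=\rho^{1/2}$.

If two states satisfy $\|\sigma-\sigma'\|_1\to2$, let $P$ be the projection onto the positive part of $\sigma-\sigma'$. Then $\tr((I-P)\sigma)$ and $\tr(P\sigma')$ tend to zero, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{hel}
P\sigma=\sigma+o(1),\qquad P\sigma'=o(1).
\end{equation}
Let $P_\alpha$ be this projection for the pair $(\sigma_\alpha,\sigma_{\bar\alpha})$. The first triple in (\ref{triples}) and passage to adjoints give
\begin{equation}\label{cut}
P_\alpha\rho=\tfrac13\sigma_\alpha+o(1),\qquad \rho P_\alpha=\tfrac13\sigma_\alpha+o(1).
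\end{equation}
In particular, $\tr(P_\alpha\rho)\to1/3$ and $P_\alpha\rho-\rho P_\alpha=o(1)$. We apply the Powers--St\o rmer inequality \cite{PS}, namely $\|\rho^{1/2}-\rho'^{1/2}\|_2^2\le\|\rho-\rho'\|_1$, to $\rho'=U\rho U$ with $U=2P_\alpha-I$. It yields
\begin{equation}\label{comm}
\|P_\alpha\xi-\xi P_\alpha\|_2\to0 .
\end{equation}

Let $\alpha$ and $\alpha'$ be in conflict, and let $P$ be the projection in (\ref{hel}) for $(\sigma_\alpha,\sigma_{\alpha'})$. By (\ref{cut}), we have $P_\alpha\rho=PP_\alpha\rho+o(1)$ and $\rho P_{\alpha'}P=o(1)$. Therefore
\[
\tr(P_{\alpha'}P_\alpha\rho)=\tr(\rho P_{\alpha'}PP_\alpha)+o(1)=o(1),
\]
and consequently
\begin{equation}\label{orth}
\|P_{\alpha'}P_\alpha\xi\|_2^2=\tr(P_{\alpha'}P_\alpha\rho P_\alpha)=o(1).
\end{equation}
Expanding the square now shows that, for each vertex $v$,
\begin{equation}\label{sum}
\Big\|\Big(I-\sum_jP_{v,j}\Big)\xi\Big\|_2^2\to1-2+1=0 .
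\end{equation}

Define a POVM for $v$ by
\[
A_{v,1}=P_{v,1},\qquad A_{v,2}=(I-P_{v,1})P_{v,2}(I-P_{v,1}),\qquad A_{v,3}=I-A_{v,1}-A_{v,2}.
\]
By (\ref{orth}) and (\ref{sum}), $\|(A_\alpha-P_\alpha)\xi\|_2\to0$ for all $\alpha$. Let $\psi=\sum_{k,l}\xi_{kl}|k\rangle|l\rangle$, and let $B_\alpha$ be the transpose of $A_\alpha$. For a conflicting pair, (\ref{comm}) gives
\[
\langle\psi,(A_\alpha\otimes B_{\alpha'})\psi\rangle=\tr(\xi A_\alpha\xi A_{\alpha'})
=\tr(\xi P_\alpha\xi P_{\alpha'})+o(1)=\tr(\xi P_\alpha P_{\alpha'}\xi)+o(1).
\]
This tends to zero by (\ref{orth}), so $G$ is approximately $3$-colourable.
\end{proof}

\begin{proof}[Proof of Lemma \ref{resolvent}]
The first claim follows from $\int_0^\infty k^2(k+u)^{-2}\,du=k$ for $k\ge0$. For the second, fix $u>0$ and put
\[
F=(K+u)^{-1},\qquad \bar F=(\bar K+u)^{-1},\qquad \Delta=K-\bar K .
\]
Then $K(K+u)^{-1}-\bar K(\bar K+u)^{-1}=u(\bar F-F)$. The resolvent identity gives
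\[
\bar F-F=\bar F\Delta F=F\Delta\bar F,\qquad F=\bar F-\bar F\Delta\bar F+\bar F\Delta F\Delta\bar F .
\]
Since $uF^2\le F$ and $\E\Delta=0$, we deduce that
\[
u^2\,\E(\bar F-F)^2=u^2\,\E[\bar F\Delta F^2\Delta\bar F]\le u\,\E[\bar F\Delta F\Delta\bar F]=u\,(\E F-\bar F).
\]
We integrate over $u$. The left side becomes the left side of the claim. The right side becomes $\E\,\phi(K)-\phi(\bar K)$, because
\[
\phi(k)=\int_0^\infty\Big(\frac{k}{1+u}-1+\frac{u}{k+u}\Big)\,du
\]
and the terms that are affine in $k$ cancel.
\end{proof}

\end{document}
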